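\documentclass{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\tb}{\overline{\tau}}
\newcommand{\Nm}{\mathrm{N}}
\DeclareMathOperator{\MT}{MT}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Higher Green's Functions, Periods, and Mazur's Conjecture in Higher Weight}
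\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\begin{abstract}
We consider the twists, of sign $-1$, of a newform of weight $2k\geq4$ by ring class characters that are unramified outside a fixed finite set. We prove that all but finitely many Galois orbits of such twists contain one whose $L$-function has a simple central zero. Assuming Grothendieck's period conjecture, a proof of which was recently announced, we deduce that all but finitely many of the twists have a simple central zero. This is the analogue of Mazur's conjecture in higher weight.
\end{abstract}

\section*{Introduction}

The vector-valued modular forms of Shimura \cite{[Sh1]} take values in the symmetric powers $V_{m}$ of the standard representation of $SL_{2}(\R)$. Zemel \cite{[Ze]} described the action of the weight changing operators on them and determined the eigenfunctions of the resulting Laplacians. An important arithmetic use of these objects involves the higher Green's functions of Gross and Zagier \cite{[GZ]}, which are eigenfunctions with a logarithmic singularity that a power of the weight raising operator takes to meromorphic modular forms. Their values at CM points are the archimedean parts of the heights of Heegner cycles, and by \cite{[GZ]} and \cite{[Zh]} these heights compute central derivatives of $L$-functions. The present paper addresses the question of whether these derivatives vanish.

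Let $f$ be a newform of weight $2k$ on $\Gamma_{0}(N)$, and let $K$ be an imaginary quadratic field whose discriminant $D$ is prime to $N$ and satisfies $\big(\frac{D}{N}\big)=1$. For every ring class character $\chi$ of $K$ of conductor prime to $N$, the functional equation forces $L(f,\chi,s)$ to vanish at the center. For weight 2, Mazur \cite{[Ma]} conjectured that in an anticyclotomic tower this zero is simple with finitely many exceptions. Rohrlich \cite{[R]} proved the analogous statement for elliptic curves with complex multiplication, and the conjecture itself was established by Cornut and Vatsal (see \cite{[C]}, \cite{[Va]}, and \cite{[CV]}). In higher weight, the central \emph{values} in the case of sign $+1$ are treated in \cite{[ChH]}, and for sign $-1$ the non-triviality of the $p$-adic classes of Heegner cycles is proved, under various hypotheses, in \cite{[How]} and \cite{[CaH]}. The latter results say nothing about the complex derivative, because the height pairing on Heegner cycles is not known to be definite when $k\geq2$.

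We prove two results for characters whose conductor $c$ is supported in a fixed finite set of primes not dividing $N$. The first one (Theorem \ref{average}) is unconditional: the average of the central derivative over suitable Galois conjugates of a \emph{single} character $\chi$ has order of magnitude $\log c$. Hence every Galois orbit of large conductor contains a twist with a simple zero. The second one (Theorem \ref{Mazur}) is the higher weight form of Mazur's conjecture: \emph{the zero is simple for all but finitely many $\chi$}. No condition of ordinariness or splitting is imposed on the primes dividing $c$, and $N$ may have inert prime factors.

The second result is conditional. It uses Grothendieck's period conjecture, in the form (P) stated in Definition \ref{Pdef}. A proof of the period conjecture, with the Mumford--Tate group governing the relations, was announced by OpenAI \cite{[O]} in December 2026 together with a formalization, and it is applied in \cite{[X]} and \cite{[W]}. We know that work only through these two references and have not verified it, so (P) appears as an explicit assumption wherever it is used. Its role is to replace the positivity of the height. It implies an analogue of Baker's theorem for CM values of higher Green's functions, and this allows one to conjugate the vanishing of a derivative, as predicted in \cite{[D]}.

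Several of the ideas that we use are due to others. Averaging over Galois conjugates is the method of \cite{[R]}. First moments of these derivatives were studied by spectral methods in \cite{[T]} and \cite{[VO]}. We use instead a sieve bound for absolute values of Hecke eigenvalues, in the manner of \cite{[Hol]} and \cite{[Kh]}, which suffices because the main term for a derivative grows with $c$. The expression of derivatives through Green's functions is the analytic half of \cite{[GZ]}, in the vector-valued form of \cite{[BY]} and \cite{[BEY]}. We include a proof because we need it for arbitrary orders. The description of archimedean heights by mixed Hodge structures comes from \cite{[Br]} and \cite{[Ha]}, and the relation between Green's functions and Eichler integrals can be found in \cite{[Me]}.

\smallskip

The paper consists of two sections. Section \ref{Green} realizes the values of higher Green's functions as periods and studies their linear relations. Section \ref{Deriv} applies this to central derivatives, evaluates the Galois averages, and proves the main theorem.

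\section{Higher Green's Functions and Periods \label{Green}}

The goal of this Section is to show that under the period conjecture, the linear relations with algebraic coefficients among CM values of higher Green's functions are generated by rational ones. Throughout, $\Qb$ is the algebraic closure of $\Q$ in $\C$.

\subsection{Biextensions}

A mixed Hodge structure $H$ over $\Q$ has Deligne's splitting $H_{\C}=\bigoplus_{a,b}I^{a,b}$, where
\[I^{a,b}=F^{a}\cap W_{a+b}\cap\Big(\overline{F}^{b}\cap W_{a+b}+\sum_{r\geq2}\overline{F}^{b-r+1}\cap W_{a+b-r}\Big).\]
Its \emph{Mumford--Tate group} $\MT(H)$ is the smallest $\Q$-subgroup of $GL(H)$ whose complex points contain the torus that defines this bigrading. It preserves every substructure of $H$, and it maps onto the Mumford--Tate group of every subquotient.

\begin{defn}
Let $X$ be a variety over $\Qb$ with a closed subvariety $X'$, set $H_{0}=H^{*}\big(X(\C),X'(\C);\Q\big)$, and let $\psi_{0}$ be the comparison isomorphism. It is a complex point of the $\Qb$-variety $\mathrm{Isom}\big(H^{*}_{dR}(X,X'),H_{0}\otimes\Qb\big)$. We denote by (P) the following assertion:
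\begin{quote}
For every such pair, the Zariski closure of $\psi_{0}$ over $\Qb$ contains $g\circ\psi_{0}$ for every $g\in\MT(H_{0})(\C)$.
\end{quote}
A mixed Hodge structure is called \emph{geometric} if it is a Tate twist of a subquotient of some $H_{0}$. \label{Pdef}
\end{defn}

Grothendieck's conjecture states that this closure is a torsor under the motivic Galois group, which contains $\MT(H_{0})$ (see \cite{[HM]}). It therefore implies (P). Direct sums of geometric structures are geometric, as one sees using disjoint unions and products with projective spaces. If $H=(H,W,F)$ is geometric then so is $\overline{H}=(H,W,\overline{F})$, which arises from the complex conjugate pair of varieties.

\begin{lem}
Assume (P), and let $H$ be geometric. Then every closed $\Qb$-subvariety of a Grassmannian of $H\otimes\Qb$ that contains $F^{p}H$ also contains $gF^{p}H$ for every $g\in\MT(H)(\C)$. \label{orbit}
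\end{lem}

\begin{proof}
A Tate twist changes the Mumford--Tate group only by scalars, which act trivially on subspaces. We may thus assume that $H=H_{1}/H_{2}$ with $H_{2}\subseteq H_{1}\subseteq H_{0}$. The space $F^{p}_{dR}=F^{p}H^{*}_{dR}(X,X')$ is defined over $\Qb$. Consider the locally closed set of isomorphisms $\psi$ for which $\psi(F^{p}_{dR})$ meets $H_{1}$ and $H_{2}$ in the same dimensions as $\psi_{0}(F^{p}_{dR})$ does. It contains the orbit of $\psi_{0}$ under $\MT(H_{0})(\C)$. On this set, the map sending $\psi$ to the image of $\psi(F^{p}_{dR})\cap H_{1}$ in $H$ is a morphism over $\Qb$. Pull the given subvariety back, apply (P), and use the surjectivity of $\MT(H_{0})\to\MT(H)$.
\end{proof}

By a \emph{biextension} we mean a mixed Hodge structure $H$ with weights in $\{0,1,2\}$, together with a rational generator $w$ of $W_{0}H\cong\Q(0)$ and a rational linear form $t$ identifying $H/W_{1}H$ with $\Q(-1)$. As $F^{1}$ has half the dimension of $H$ and does not contain $w$, the space $F^{1}\cap(\overline{F}^{1}+\C w)$ is non-zero. The form $t$ is injective on it, since $F^{1}\cap\overline{F}^{1}=0$ in weight 1. Hence there is a unique $v\in F^{1}$ with $t(v)=1$ lying in $\overline{F}^{1}+\C w$. Writing $v=v'+\eta w$ with $v'\in\overline{F}^{1}$, the uniqueness gives $\overline{v'}=v$. We have thus defined a number $\eta(H)$ by
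\begin{equation}
v-\overline{v}=\eta(H)w,\qquad v\in F^{1},\quad t(v)=1. \label{etadef}
\end{equation}
Up to normalization this is the height from \cite{[Ha]}. Clearly $\eta(\overline{H})=-\eta(H)$.

\begin{prop}
Assume (P), and let $H_{1},\ldots,H_{n}$ be geometric biextensions. Then the space of all $\alpha\in\Qb^{n}$ with $\sum_{r}\alpha_{r}\eta(H_{r})=0$ is spanned by vectors from $\Q^{n}$. \label{rational}
\end{prop}

\begin{proof}
Set $H=\bigoplus_{r}(H_{r}\oplus\overline{H}_{r})$, and let $\nu_{r}$ be the endomorphism $x\mapsto t(x)w$ of the vector space $H_{r}$. Let $\mathfrak{z}\subseteq\Q^{2n}$ be the space of vectors $(z_{r},z_{r}')_{r}$ for which $\bigoplus_{r}(z_{r}\nu_{r}\oplus z_{r}'\nu_{r})$ lies in the Lie algebra of $\MT(H)$. It suffices to prove that $\sum_{r}\alpha_{r}\eta(H_{r})=0$ if and only if $\sum_{r}\alpha_{r}(z_{r}-z_{r}')$ vanishes on $\mathfrak{z}$.

Let $Y$ act on $I^{a,b}$ as $a+b$. Both $Y$ and $\overline{Y}$ lie in the complexified Lie algebra of $\MT(H)$. In a biextension we have $I^{1,1}=\C v$ and $I^{0,0}=\C w$, while $\bigoplus_{a+b=1}I^{a,b}$ is stable under conjugation. Hence $Y-\overline{Y}$ vanishes on $W_{1}$ and takes $v$ to $2(v-\overline{v})$. It follows that $\big(\eta(H_{r}),-\eta(H_{r})\big)_{r}\in\mathfrak{z}\otimes\C$, which proves the ``if'' part.

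Conversely, for subspaces $U$ and $U'$ of a biextension, of half its dimension, define $\eta(U,U')$ by requiring $v-v'=\eta(U,U')w$ with $v\in U$, $v'\in U'$, and $t(v)=1$. This is a rational function over $\Q$ on the product of two Grassmannians. It is regular wherever $w\notin U'$ and $U\cap(U'+\C w)$ is a line on which $t\neq0$. By Lemma \ref{orbit}, a relation $\sum_{r}\alpha_{r}\eta(F^{1}H_{r},\overline{F}^{1}H_{r})=0$ continues to hold after we apply the exponential of any element of $\mathfrak{z}$. This operation preserves the regularity and adds $z_{r}-z_{r}'$ to the $r$th value of $\eta$, so that $\sum_{r}\alpha_{r}(z_{r}-z_{r}')=0$.
\end{proof}

\subsection{Green's Functions and Vector-Valued Modular Forms}

Fix an integer $j\geq1$ and an imaginary quadratic field $K$ of discriminant $D$. Let $B$ be an indefinite quaternion algebra over $\Q$ (possibly split), and identify $B\otimes\R$ with $M_{2}(\R)$. Let $\Gamma$ be a principal congruence subgroup, of level at least 3, of the norm 1 units in a maximal order of $B$. The quotient $Y_{\Gamma}=\Gamma\backslash\mathcal{H}$ of the upper half-plane and its universal abelian surface are defined over $\Qb$. A \emph{$K$-point} of $\mathcal{H}$ is the fixed point of an embedding of $K$ into $B$. Its image in $Y_{\Gamma}$ is an algebraic point.

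Let $P_{j}$ be the Legendre polynomial, and for $x>1$ let $Q_{j}(x)=\frac{1}{2}\int_{-1}^{1}\frac{P_{j}(w)}{x-w}dw$ be the Legendre function of the second kind. The \emph{higher Green's function} is
\[G^{\Gamma}(\tau,z)=-2\sum_{\gamma\in\Gamma}Q_{j}\big(\cosh\mathrm{dist}(\tau,\gamma z)\big),\qquad\tau=x+iy\notin\Gamma z.\]
We recall its properties from Section II.2 of \cite{[GZ]}. It satisfies $4y^{2}\partial_{\tau}\partial_{\tb}G^{\Gamma}=j(j+1)G^{\Gamma}$. Near $z$ it equals $A_{1}\log|\tau-z|^{2}+A_{2}$, with $A_{1}$ and $A_{2}$ real-analytic and $A_{1}(z)=1$. At a cusp its Fourier expansion consists of a multiple of $y^{-j}$ and of exponentially decreasing terms.

As in \cite{[Ze]}, we write $\delta_{l}=\partial_{\tau}+\frac{l}{2iy}$ and $\delta_{l}^{r}=\delta_{l+2r-2}\circ\cdots\circ\delta_{l}$, and use the basis
\[e_{r}(\tau)=\frac{1}{(2iy)^{j-r}}\binom{\tau}{1}^{j+r}\binom{\tb}{1}^{j-r},\qquad-j\leq r\leq j,\]
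of $V_{2j}$. If $\varphi$ has weight $2r$ then $\varphi e_{r}$ is $\Gamma$-equivariant, and differentiation gives
\begin{equation}
\begin{split}\partial_{\tau}(\varphi e_{r})&=(\delta_{2r}\varphi)e_{r}-(j+r)\varphi e_{r-1},\\ 4y^{2}\partial_{\tb}(\varphi e_{r})&=(4y^{2}\partial_{\tb}\varphi)e_{r}-(j-r)\varphi e_{r+1}.\end{split} \label{diffe}
\end{equation}
The vector $e=i^{j}e_{0}$ is real. We let $\langle\cdot,\cdot\rangle$ be the invariant bilinear form on $V_{2j}$ with $\langle e,e\rangle=1$, so that $\langle e_{r},e\rangle=0$ for $r\neq0$.

\begin{lem}
Write $G=G^{\Gamma}(\cdot,z)$, and set $\Phi=\frac{j!}{(2j)!}\delta_{0}^{j+1}G$ and $\omega=i^{j}\Phi(\tau)\binom{\tau}{1}^{2j}d\tau$.
\begin{enumerate}[$(i)$]
\item The function $\Phi$ is a meromorphic modular form of weight $2j+2$. It vanishes at the cusps, and its only pole on $Y_{\Gamma}$ is at $z$, of order at most $j+1$.
\item The residue of $\omega$ at $z$ is $e(z)$.
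\item We have $\omega+\overline{\omega}=dU$ for a $\Gamma$-equivariant function $U$ with $\langle U,e\rangle=G$.
\end{enumerate} \label{Eichler}
\end{lem}

\begin{proof}
Put $\varphi_{r}=\frac{j!}{(j+r)!}\delta_{0}^{r}G$, so that $\delta_{2r}\varphi_{r}=(j+r+1)\varphi_{r+1}$ and $\Phi=\delta_{2j}\varphi_{j}$. The relation $4y^{2}\partial_{\tb}\circ\delta_{l}=\delta_{l-2}\circ4y^{2}\partial_{\tb}-l$ and the differential equation of $G$ yield, by induction,
\[4y^{2}\partial_{\tb}\varphi_{r}=(j-r+1)\varphi_{r-1},\qquad r\geq1.\]
With $r=j+1$ this shows that $\Phi$ is holomorphic away from $\Gamma z$. The rest of part $(i)$ follows from the local expansions of $G$, since $\delta_{0}^{j+1}y^{-j}=0$.

Now set $u=\sum_{r=1}^{j}\varphi_{r}e_{r}$. When we apply Equation \eqref{diffe} both sums telescope, and we get $\partial_{\tau}u=\Phi e_{j}-(\partial_{\tau}G)e_{0}$ and $\partial_{\tb}u=-G\partial_{\tb}e_{0}$. Therefore
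\[\omega=d(i^{j}u)+(\partial G)e+G\,\overline{\partial}e.\]
Integrating over a circle that shrinks to $z$ proves part $(ii)$. Adding the complex conjugate equality proves part $(iii)$, with $U=Ge+i^{j}u+\overline{i^{j}u}$.
\end{proof}

Identify the real form of $V_{2}$ equivariantly with the traceless part of $B\otimes\R$, in such a way that $\frac{1}{2y}\binom{\tau}{1}\binom{\tb}{1}$ has square $-1$. This gives a rational structure on $V_{2}$, and hence on the quotient $V_{2j}$ of $\Sym^{j}V_{2}$. If $z$ is a $K$-point then $v_{z}=|D|^{j/2}e(z)$ is rational, so that the form $\langle\cdot,\cdot\rangle$ is rational as well. We obtain a variation of Hodge structures $\V$ of weight 0 on $Y_{\Gamma}$, in which $e_{r}$ has type $(r,-r)$. It is a direct summand of the $j$th tensor power of the endomorphisms of the first homology of the universal abelian surface.

\begin{prop}
If $z$ and $z'$ are $K$-points that are distinct in $Y_{\Gamma}$, then there is a geometric biextension $H$ with $2\pi i\,\eta(H)=-|D|^{j}G^{\Gamma}(z',z)$. \label{Gperiod}
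\end{prop}

\begin{proof}
Consider $H'=H^{1}\big(Y_{\Gamma}\setminus\{z\},\{z'\};\V\big)$. Let $\mathcal{A}$ be the $2j$-fold fiber power of the universal abelian surface over $Y_{\Gamma}\setminus\{z\}$. The Leray spectral sequence, which is split by multiplication by integers on the fibers, presents $H'$ as a summand of $H^{2j+1}(\mathcal{A},\mathcal{A}_{z'})(j)$. Hence $H'$ is geometric, and its Hodge filtration is computed by the logarithmic de Rham complex of $\V$ (see \cite{[Zu]}).

Since $\V$ has no invariants, we have $W_{0}H'=\V_{z'}$. The graded piece of weight 1 is the parabolic cohomology of $Y_{\Gamma}$, and integration around $z$ identifies the piece of weight 2 with $\V_{z}(-1)$. The cusps contribute in weight $2j+2>2$. Let $H$ be the pre-image of $\Q v_{z}$ in $W_{2}H'$, modulo the orthogonal complement of $v_{z'}$ in $\V_{z'}$. As $v_{z}$ and $v_{z'}$ have type $(0,0)$, this is a geometric biextension. We take $t$ to be the coefficient of $v_{z}$, and normalize $w$ by $\langle w,v_{z'}\rangle=1$.

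Classes in $H'_{\C}$ are pairs consisting of a closed form and a vector at $z'$, modulo the pairs $\big(dU,U(z')\big)$. We claim that $(\omega,0)$ lies in $F^{1}W_{2}H'$. It lies in $W_{2}$ because $\Phi$ vanishes at the cusps. Near $z$ the form $\omega$ takes values in $F^{j}\V$ and has a pole of order at most $j+1$. Each integration by parts lowers both the order of the pole and the index of the filtration by 1. After $j$ steps we get a local meromorphic section $\sigma$ of $F^{1}\V$ such that $\omega-d\sigma$ has at most a simple pole and takes values in $F^{0}\V$. Let $\xi$ be a smooth function that equals 1 near $z$ and is supported in a small disc avoiding $z'$. Then $\omega-d(\xi\sigma)$ lies in $F^{1}$ of the smooth logarithmic complex, which proves the claim.

By Lemma \ref{Eichler}, the class $v=\frac{|D|^{j/2}}{2\pi i}(\omega,0)$ satisfies $t(v)=1$ and
\[v-\overline{v}=\frac{|D|^{j/2}}{2\pi i}(dU,0)=-\frac{|D|^{j/2}}{2\pi i}\big(0,U(z')\big).\]
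Pairing with $v_{z'}$ and comparing with Equation \eqref{etadef} yields the result.
\end{proof}

Let $\mathcal{G}\subseteq\R$ be the $\Q$-span of the logarithms of the primes and of the values $G^{\Gamma}(z',z)$, for all $B$ and $\Gamma$ and all pairs of $K$-points that are distinct in $Y_{\Gamma}$.

\begin{cor}
Assume (P). If $\sum_{r}\alpha_{r}g_{r}=0$ with $g_{r}\in\mathcal{G}$ and $\alpha_{r}\in\Qb$, then $\sum_{r}\sigma(\alpha_{r})g_{r}=0$ for every automorphism $\sigma$ of $\Qb$. \label{Baker}
\end{cor}

\begin{proof}
The biextension $H^{1}(\mathbb{G}_{m},\{1,p\})$ has $2\pi i\,\eta=\pm2\log p$, by the last calculation with $\omega=\frac{dx}{x}$. Together with Proposition \ref{Gperiod}, this shows that every element of $\mathcal{G}$ is a rational combination of numbers $2\pi i\,\eta(H)$ with $H$ geometric. Now apply Proposition \ref{rational}.
\end{proof}

\section{Central Derivatives \label{Deriv}}

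We now relate the central derivatives to the space $\mathcal{G}$ and evaluate their averages over Galois orbits.

\subsection{Conjugating a Vanishing Derivative}

Let $f=\sum_{n}\lambda(n)n^{k-1/2}q^{n}$ be a normalized newform of weight $2k$ on $\Gamma_{0}(N)$, where $q=e^{2\pi i\tau}$. The numbers $\lambda(n)$ are real, and by Deligne's bound $|\lambda(n)|$ is at most the number $\sigma_{0}(n)$ of divisors of $n$. Let $\varepsilon=\big(\frac{D}{\cdot}\big)$ be the character of $K$. We assume from now on that
\begin{equation}
\gcd(N,D)=1\qquad\text{and}\qquad\varepsilon(N)=1. \label{sign}
\end{equation}
The twist $f\otimes\varepsilon$ has level $ND^{2}$, and therefore differs from $f$.

For $c$ prime to $N$ let $\Oc_{c}$ be the order of conductor $c$ in $K$, with discriminant $d=c^{2}D$. A \emph{ring class character of conductor $c$} is a character $\chi$ of $\Pic(\Oc_{c})$ that does not factor through $\Pic(\Oc_{c'})$ for any proper divisor $c'$ of $c$. Writing $L^{(M)}$ for an $L$-function without its Euler factors at the primes dividing $M$, we have
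\[L(f,\chi,s)=L^{(Nc)}(2s,\varepsilon)\sum_{(\fa,c)=1}\frac{\chi(\fa)\lambda(\Nm\fa)}{\Nm\fa^{s}},\]
where the sum is over integral ideals. By Rankin--Selberg theory (see \cite{[L]}, and Chapter IV of \cite{[GZ]} for $c=1$), the function
\begin{equation}
\Lambda(s)=R^{s}\,\Gamma\big(s+k-\tfrac{1}{2}\big)^{2}L(f,\chi,s),\qquad R=\frac{N|d|}{4\pi^{2}}, \label{Lambda}
\end{equation}
is entire and bounded in vertical strips, and $\Lambda(s)=-\varepsilon(N)\Lambda(1-s)=-\Lambda(1-s)$. In this Subsection we assume that $k\geq2$, and set $j=k-1$.

An invertible $\Oc_{c}$-ideal $\fa$ is an even lattice with the quadratic form $\mathbf{q}_{\fa}(x)=\Nm x/\Nm\fa$, and its dual is $\fa'=\fa/\sqrt{d}$. Let $\rho_{\fa}$ be the Weil representation on the space with basis $\{\fe_{\mu}\}_{\mu\in\fa'/\fa}$. It is unitary and factors through $SL_{2}(\Z/d\Z)$, and a diagonal matrix with entries $t^{\pm1}$ multiplies $\fe_{0}$ by $\varepsilon(t)$. The theta series $\sum_{\mu}\theta_{\fa,\mu}\fe_{\mu}$, where $\theta_{\fa,\mu}=\sum_{x\in\mu}q^{\mathbf{q}_{\fa}(x)}=\sum_{n}r_{\fa}(n,\mu)q^{n}$, has weight 1 and representation $\rho_{\fa}$. For another such ideal $\fb$ we consider the Eisenstein series
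\[E_{\fb}(\tau,s)=\sum_{\gamma\in\Gamma_{\infty}\backslash SL_{2}(\Z)}(y^{s}\fe_{0})\big|_{1,\overline{\rho}_{\fb}}\gamma=\sum_{\mu}E_{\fb,\mu}(\tau,s)\fe_{\mu},\]
where $\Gamma_{\infty}$ is the stabilizer of $\infty$. It is the incoherent series attached to the negative definite lattice $(\fb,-\mathbf{q}_{\fb})$. We recall the following facts from Section 2 of \cite{[BY]} and from \cite{[KY]}.

\begin{prop}
The series $E_{\fb}(\tau,s)$ continues meromorphically in $s$ and vanishes at $s=0$. Its derivative there has the components
\[\sum_{n>0}\kappa(n,\mu)q^{n}+\kappa_{0}(y,\mu)-2\sum_{n>0}r(n,\mu)q^{-n}\int_{n}^{\infty}e^{-4\pi ay}\frac{da}{a},\]
in which $n$ runs over $\frac{1}{d}\Z$ and the coefficients are as follows.
\begin{enumerate}[$(i)$]
\item The term $\kappa_{0}(y,\mu)$ is a linear combination of 1 and $\log y$, and each $\kappa(n,\mu)$ is a rational combination of logarithms of primes.
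\item The number $r(n,\mu)$ is the average, over a finite set of finite id\`{e}les $h$ of $K$ of norm 1 that is independent of $n$ and $\mu$, of the number of vectors $x$ with $\mathbf{q}_{\fb}(x)=n$ in the coset $h\mu$ of the lattice $h\fb$.
\end{enumerate} \label{Eis}
\end{prop}

Part $(ii)$ is the Siegel--Weil formula. The rationality in part $(i)$ holds for every order: the coefficient of $E_{\fb}$ with index $n>0$ equals $\frac{2\pi+O(s)}{\sqrt{|d|}L(1+2s,\varepsilon)}$ times a finite product of rational functions of the $p^{-2s}$ over $\Q$. This product vanishes at $s=0$, and $\sqrt{|d|}L(1,\varepsilon)\in\Q\pi$.

Choose a prime $\ell\equiv N\pmod{d}$. It splits in $K$ by Equation \eqref{sign}, so that $\Oc_{c}$ has an invertible ideal $\mathfrak{l}$ of norm $\ell$. Given $\fa$, we set $\fb=\fa\mathfrak{l}$. The inclusion identifies $\fb'/\fb$ with $\fa'/\fa$, and on this group $\mathbf{q}_{\fa}=\ell\mathbf{q}_{\fb}\equiv N\mathbf{q}_{\fb}\pmod{1}$. It follows that on $SL_{2}(\Z/d\Z)$ we have
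\begin{equation}
\rho_{\fa}\big(\begin{smallmatrix}\alpha & \beta \\ Nu & v\end{smallmatrix}\big)=\rho_{\fb}\big(\begin{smallmatrix}\alpha & N\beta \\ u & v\end{smallmatrix}\big). \label{Weil}
\end{equation}
Indeed, this is clear for upper unipotent matrices. For lower unipotent ones, the vector $\sum_{\nu}e^{-2\pi i(\mu,\nu)_{\fa}}\fe_{\nu}$ is an eigenvector of both sides, with the common eigenvalue $e^{-2\pi iNu\mathbf{q}_{\fa}(\mu)}=e^{-2\pi iu\mathbf{q}_{\fb}(N\mu)}$. Therefore
\[\Psi_{\fa}(\tau,s)=\sum_{\mu}\theta_{\fa,\mu}(\tau)\cdot\frac{1}{(2\pi i)^{j}}\delta_{1}^{j}\big[E_{\fb,\mu}(N\tau,s)\big]\]
is modular of weight $2k$ on $\Gamma_{0}(N)$. We denote by $\Psi_{\fa}'$ its derivative at $s=0$, and by $(\cdot,\cdot)_{N}$ the Petersson product on $\Gamma_{0}(N)$.

\begin{lem}
If $\chi$ has conductor $c$, then $\sum_{\fa\in\Pic(\Oc_{c})}\overline{\chi}(\fa)(\Psi_{\fa}',f)_{N}$ is a non-zero multiple of $L'\big(f,\chi,\frac{1}{2}\big)$. \label{unfold}
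\end{lem}

\begin{proof}
For $\gcd(u,v,d)=1$ put $w(u,v)=\overline{\rho}_{\fa}(\gamma)^{-1}\fe_{0}$, where $\gamma\in SL_{2}(\Z/d\Z)$ has lower row $(u,v)$. For $M|N$ and large $\Re s$, the series
\[\mathcal{S}_{M}=\frac{1}{2}\sum_{M|u,\ \gcd(u,v,d)=1}\frac{w(u,v)y^{s}}{(u\tau+v)|u\tau+v|^{2s}}\]
has weight 1 and representation $\overline{\rho}_{\fa}$ on $\Gamma_{0}(M)$. From $w(tu,tv)=\varepsilon(t)w(u,v)$ and Equation \eqref{Weil} we get $L^{(c)}(1+2s,\varepsilon)E_{\fb}(N\tau,s)=N^{s}\mathcal{S}_{N}$. Restricting the sum defining $\mathcal{S}_{N}$ to those $v$ that are prime to $N$ gives
\[\sum_{t|N}\frac{\mu(t)\varepsilon(t)}{t^{1+2s}}\mathcal{S}_{N/t}=L^{(Nc)}(1+2s,\varepsilon)\sum_{\gamma\in\Gamma_{\infty}\backslash\Gamma_{0}(N)}(y^{s}\fe_{0})\big|_{1,\overline{\rho}_{\fa}}\gamma,\]
with $\mu(t)$ the M\"{o}bius function. The terms with $t>1$ produce functions of smaller level, which are orthogonal to the newform $f$. The weight raising operators commute with the slash operators, and $(2\pi i)^{-j}\delta_{1}^{j}y^{s}=(-4\pi)^{-j}(s+1)\cdots(s+j)y^{s-j}$. Unfolding therefore shows that $\big(\Psi_{\fa}(\cdot,s),f\big)_{N}$ equals
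\[\frac{(s+1)\cdots(s+j)N^{s}\Gamma(s+k)}{(-4\pi)^{j}(4\pi)^{s+k}}\prod_{p|N}\Big(1-\frac{\varepsilon(p)}{p^{1+2s}}\Big)\cdot\sum_{n\geq1}\frac{r_{\fa}(n,0)\lambda(n)}{n^{s+1/2}}.\]
The factor in front of the last sum is holomorphic and non-zero at $s=0$.

Now, $\sum_{\fa}\overline{\chi}(\fa)r_{\fa}(n,0)$ is $|\Oc_{c}^{\times}|$ times the sum of $\chi$ over the integral invertible $\Oc_{c}$-ideals of norm $n$. This sum vanishes if some prime $p$ divides both $n$ and $c$. Indeed, the non-units of $\Oc_{c}\otimes\Z_{p}$ form the set $p\Oc_{c/p}\otimes\Z_{p}$, so that $(\Oc_{c/p}\otimes\Z_{p})^{\times}$ permutes these ideals, and $\chi$ is non-trivial on that group. The sum over $\fa$ thus produces $L\big(f,\chi,s+\frac{1}{2}\big)$ times a function that is holomorphic and non-zero at $s=0$. Differentiating there completes the proof, since $L\big(f,\chi,\frac{1}{2}\big)=0$.
\end{proof}

The function $\Psi_{\fa}'$ is $O(y^{-j}\log y)$ at every cusp. Writing $\Psi_{\fa}'=\sum_{m}b_{m}(Y)q^{m}$ with $Y=4\pi y$, its holomorphic projection is therefore the cusp form $\sum_{m\geq1}h_{\fa}(m)q^{m}$ with
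\[h_{\fa}(m)=\frac{m^{2j+1}}{(2j)!}\int_{0}^{\infty}b_{m}(Y)e^{-mY}Y^{2j}dY\]
(see Section IV.5 of \cite{[GZ]}).

\begin{lem}
If some prime that is inert in $K$ divides $m$ to an odd power, then $h_{\fa}(m)\in\mathcal{G}$. \label{proj}
\end{lem}

\begin{proof}
For $a\geq0$ and real $\nu$ we have $e^{-aY}q^{\nu}=\overline{q}^{a}q^{\nu+a}$, and hence
\[\frac{1}{(2\pi i)^{j}}\delta_{1}^{j}(e^{-aY}q^{\nu})=e^{-aY}q^{\nu}\sum_{r=0}^{j}\binom{j}{r}\frac{j!}{r!}(\nu+a)^{r}(-Y)^{r-j}.\]
Recall that $P_{j}(1-2x)=\sum_{r}\binom{j}{r}\binom{j+r}{r}(-x)^{r}$. The product of the last expression with $q^{m-\nu}$ thus contributes to the $m$th coefficient of the projection the number
\begin{equation}
C_{m}\Big(\frac{m}{m+a}\Big)^{j+1}P_{j}\Big(1-2\frac{\nu+a}{m+a}\Big),\qquad C_{m}=(-m)^{j}\Big/\binom{2j}{j}. \label{contrib}
\end{equation}
For $a=0$ this is rational. Hence the terms involving $\kappa(n,\mu)$, of which there are finitely many, contribute a rational combination of logarithms of primes. Our assumption implies that $m$ is not a value of $\mathbf{q}_{\fa}$ on $K$, so that the terms involving $\kappa_{0}$ do not contribute.

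For the remaining terms we have $\nu=-Nn$, and we must integrate the expression from Equation \eqref{contrib} against $\frac{da}{a}$ over $a\geq Nn$. Set $x=1+\frac{2Nn}{m}$, and take the argument $w$ of $P_{j}$ as the variable. Then $\frac{m}{m+a}=\frac{1+w}{1+x}$ and $a=m\frac{x-w}{1+w}$, and the integral becomes
\[C_{m}\int_{-1}^{1}\Big(\frac{1+w}{1+x}\Big)^{j}\frac{P_{j}(w)}{x-w}dw=2C_{m}Q_{j}(x),\]
since $P_{j}$ is orthogonal to polynomials of smaller degree. The integrals of the absolute values are $O(n^{-j-1})$, which justifies integrating term by term. These terms therefore add up to
\[-4C_{m}\sum_{\mu}\sum_{n>0}r_{\fa}(m+Nn,\mu)\,r(n,\mu)\,Q_{j}\Big(1+\frac{2Nn}{m}\Big).\]

Let $B=K\oplus K\iota$, with $\iota^{2}=N/\ell$ and $\iota x=\overline{x}\iota$ for $x\in K$. This quaternion algebra is indefinite, and we let $z$ be the fixed point of $K^{\times}$. The reduced norm of $\beta=x_{1}+x_{2}\iota$ is $\Nm\fa\cdot\big(\mathbf{q}_{\fa}(x_{1})-N\mathbf{q}_{\fb}(x_{2})\big)$, and when it equals $m\Nm\fa$ we have
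\[\cosh\mathrm{dist}(z,\beta z)=1+\frac{2N\mathbf{q}_{\fb}(x_{2})}{m}.\]
For each $h$ from Proposition \ref{Eis}, the elements $\beta$ with $x_{1}\in\mu$ and $x_{2}\in h\mu$ for some $\mu$ form a lattice in $B$. Our double sum is the average, over these finitely many lattices, of the sum of $Q_{j}\big(\cosh\mathrm{dist}(z,\beta z)\big)$ over the lattice elements of reduced norm $m\Nm\fa$. All such elements have $x_{2}\neq0$, that is, $\beta z\neq z$. A small enough $\Gamma$ preserves each of the lattices under left multiplication, and it has finitely many orbits on the elements of a given non-zero norm. The orbit of $\beta$ contributes $-\frac{1}{2}G^{\Gamma}(z,\beta z)$, which lies in $\mathcal{G}$.
\end{proof}

Let $E_{0}$ be the number field generated by the coefficients of all the newforms of weight $2k$ on the groups $\Gamma_{0}(M)$ with $M|N$.

\begin{prop}
Assume (P), and let $k\geq2$. If $L'\big(f,\chi,\frac{1}{2}\big)=0$, then $L'\big(f,\chi^{\sigma},\frac{1}{2}\big)=0$ for every $\sigma\in\mathrm{Gal}(\Qb/E_{0})$. \label{conj}
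\end{prop}

\begin{proof}
Write $a_{m}(g)$ for the Fourier coefficients of a cusp form $g$ of weight $2k$ on $\Gamma_{0}(N)$. For $m$ prime to $N$ we have $a_{m}(g)=\sum_{f'}x_{f'}a_{m}(f')$, where $f'$ runs over the newforms just mentioned and $x_{f}=(g,f)_{N}/(f,f)_{N}$. Since $f\otimes\varepsilon\neq f$, there is an inert prime $p_{0}\nmid N$ with $a_{p_{0}}(f)\neq0$. The functions $m\mapsto a_{m}(f')$ on the integers prime to $Np_{0}$ are linearly independent. We can thus find finitely many $\gamma_{m}\in E_{0}$, indexed by such integers, for which $\sum_{m}\gamma_{m}a_{p_{0}m}(f')$ is 1 for $f'=f$ and 0 otherwise. Then $x_{f}=\sum_{m}\gamma_{m}a_{p_{0}m}(g)$ for every $g$.

By Lemma \ref{unfold}, the vanishing of $L'\big(f,\chi,\frac{1}{2}\big)$ is therefore equivalent to
\[\sum_{\fa}\sum_{m}\overline{\chi}(\fa)\gamma_{m}h_{\fa}(p_{0}m)=0,\]
and the same holds for $\chi^{\sigma}$, which has the same conductor. The numbers $h_{\fa}(p_{0}m)$ lie in $\mathcal{G}$ by Lemma \ref{proj}, so that Corollary \ref{Baker} applies.
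\end{proof}

\subsection{Averages over Galois Orbits}

Nothing in this Subsection depends on (P) until Theorem \ref{Mazur}. The implied constants, as well as the exponents denoted by $C$, may depend on $f$, on $K$, and on the set $S$ and the field $E$ introduced below.

We shall use the following case of the theorem of Nair and Tenenbaum, in the uniform version of Henriot \cite{[He]}. Let $F$ be a multiplicative function with $0\leq F\leq\sigma_{0}$. Let $P$ be a primitive irreducible quadratic polynomial over $\Z$, having $\varrho(p)$ roots modulo $p$, whose coefficients are bounded by $Z^{A}$ for a fixed $A$. Then for large $Z$ we have
\begin{equation}
\sum_{Z<n\leq2Z}F\big(|P(n)|\big)\ll Z(\log\log Z)^{C}\exp\bigg(\sum_{p\leq Z}\frac{\varrho(p)\big(F(p)-1\big)}{p}\bigg), \label{sieve}
\end{equation}
uniformly in $F$ and $P$. The power of $\log\log Z$ bounds the local factors at the primes dividing the discriminant or the leading coefficient of $P$.

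\begin{lem}
Let $\phi(u,v)=au^{2}+buv+a'v^{2}$ be a reduced, primitive, positive definite form of discriminant $d=c^{2}D$, with $c$ large. Then the number of integer pairs with $v\neq0$ and $\phi(u,v)\leq X$ is $O(X/c)$. If $c^{3/2}\leq X\leq c^{3}$, then
\[\sum_{v\neq0,\ \phi(u,v)\leq X}\big|\lambda\big(\phi(u,v)\big)\big|\ll\frac{X}{c}(\log\log c)^{C}.\] \label{forms}
\end{lem}

\begin{proof}
The pairs in question satisfy $1\leq|v|\leq v_{0}=2\sqrt{aX/|d|}$ and $|u|\leq u_{0}=\big\lceil2\sqrt{X/a}\big\rceil$. If there are any then $X\geq\frac{3a}{4}$, so that $u_{0}v_{0}\ll X/c$. This is the first assertion.

For the second one note that $u_{0}\gg c^{1/4}$, since $a\ll c$. Fix $v$. The content $g$ of the polynomial $\phi(\cdot,v)$ divides $\gcd(a,v^{2})$. Let $F$ be the multiplicative function that coincides with $\sigma_{0}$ on the powers of primes dividing $v$ and with $|\lambda|$ on the other prime powers. Then $|\lambda(gn)|\leq\sigma_{0}(g)F(n)$ for all $n$. We apply Equation \eqref{sieve} to $P(n)=\phi(n-5u_{0},v)/g$ with $Z=3u_{0}$.

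For $p\nmid2avdN$ we have $\varrho(p)=1+\varepsilon(p)$ and
\[F(p)-1\leq\tfrac{1}{2}\big(\lambda(p)^{2}-1\big)=\tfrac{1}{2}\lambda(p^{2}).\]
The sum of $\frac{1}{p}$ over the other primes is at most $\log\log\log c+O(1)$. Up to a bounded error, $\sum_{p\leq Z}\big(1+\varepsilon(p)\big)\lambda(p^{2})/p$ is the logarithm of $L(s,\Sym^{2}f)L(s,\Sym^{2}f\otimes\varepsilon)$ at $s=1+\frac{1}{\log Z}$. This product is holomorphic at $s=1$ because $f\otimes\varepsilon\neq f$ (see \cite{[Sh2]}), so that the sum is bounded from above. The sum over $u$ is therefore $O\big(\sigma_{0}(g)u_{0}(\log\log c)^{C}\big)$. Finally, $p^{r}|v^{2}$ if and only if $p^{\lceil r/2\rceil}|v$, whence
\[\sum_{1\leq v\leq v_{0}}\sigma_{0}\big(\gcd(a,v^{2})\big)\leq v_{0}\prod_{p|a}\Big(1+\frac{2}{p-1}\Big)\ll v_{0}(\log\log c)^{2}.\qedhere\]
\end{proof}

Fix now a finite set $S$ of primes not dividing $N$, and let $\mathcal{X}_{S}$ be the set of ring class characters of $K$ whose conductor is divisible only by primes from $S$. The orders of these characters involve only primes from a fixed finite set $S'$, which we take to contain 2. Given a number field $E$, choose an integer $M$ whose prime divisors are precisely the elements of $S'$, and such that $\Q(\zeta_{M})$ contains $E\cap\Q(\zeta_{M^{r}})$ for every $r$. Then for $\chi\in\mathcal{X}_{S}$ and $t\in\Z$, the character $\chi^{1+Mt}$ is conjugate to $\chi$ over $E$.

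\begin{lem}
For $\chi\in\mathcal{X}_{S}$ of conductor $c$, let $H_{\chi}\subseteq\Pic(\Oc_{c})$ be the kernel of $\chi^{M}$.
\begin{enumerate}[$(i)$]
\item The order of $H_{\chi}$ is bounded independently of $\chi$.
\item There exists $\delta>0$ such that every integral ideal $\fa\neq\overline{\fa}$ that is prime to $c$ and whose class is in $H_{\chi}$ satisfies $\Nm\fa\gg c^{\delta}$.
\end{enumerate} \label{group}
\end{lem}

\begin{proof}
Suppose that $p^{r}$ exactly divides $c$, with $r\geq3$. The $p$-adic logarithm identifies the kernel of $\Pic(\Oc_{c})\to\Pic(\Oc_{c/p^{r-2}})$ with $p^{2}\Oc_{K}/(p^{2}\Z+p^{r}\Oc_{K})$, which is cyclic of order $p^{r-2}$. As $\chi$ has conductor $c$, it is non-trivial on the subgroup of order $p$, and hence injective on this kernel. The order of $\chi$ is thus $\gg c$, while $|\Pic(\Oc_{c})|\ll c$. Therefore $|H_{\chi}|\leq M|\ker\chi|$ is bounded, proving part $(i)$.

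For part $(ii)$, the ideal $\fa^{|H_{\chi}|}$ is generated by an element of $\Oc_{c}$. This element is not in $\Z$ since $\fa\neq\overline{\fa}$, so that its norm is at least $|d|/4$.
\end{proof}

\begin{thm}
Let $f$ be a newform of weight $2k\geq2$ on $\Gamma_{0}(N)$, let $K$ satisfy Equation \eqref{sign}, and let $S$, $E$, and $M$ be as above. If $\chi\in\mathcal{X}_{S}$ has order $n$ and large conductor $c$, then
\[\frac{1}{n}\sum_{t=1}^{n}L'\big(f,\chi^{1+Mt},\tfrac{1}{2}\big)=C_{\chi}\log c+O\big((\log\log c)^{C}\big),\]
where $C_{\chi}$ belongs to a fixed finite set of positive numbers. In particular, all but finitely many $\chi\in\mathcal{X}_{S}$ have a conjugate $\chi^{\sigma}$ over $E$ with $L'\big(f,\chi^{\sigma},\frac{1}{2}\big)\neq0$. \label{average}
\end{thm}

\begin{proof}
The functional equation of the function from Equation \eqref{Lambda} gives $\Lambda'\big(\frac{1}{2}\big)=\frac{2}{2\pi i}\int_{\Re s=2}\Lambda\big(\frac{1}{2}+s\big)\frac{ds}{s^{2}}$. Explicitly, we have
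\[L'\big(f,\chi,\tfrac{1}{2}\big)=2\sum_{(\fa,c)=1}\frac{\chi(\fa)\lambda(\Nm\fa)}{\sqrt{\Nm\fa}}W\Big(\frac{\Nm\fa}{R}\Big),\]
where
\[W(x)=\frac{1}{2\pi i}\int_{\Re s=2}L^{(Nc)}(1+2s,\varepsilon)\frac{\Gamma(s+k)^{2}}{\Gamma(k)^{2}}x^{-s}\frac{ds}{s^{2}}.\]
Only finitely many functions $W$ occur. Moving the contour shows that $W(x)\ll1+|\log x|$, and that $W(x)\ll x^{-10}$ for $x\geq1$. The average of $\chi^{1+Mt}(\fa)$ over $t$ equals $\chi(\fa)$ if the class of $\fa$ is in $H_{\chi}$, and it vanishes otherwise. The average in question is thus the same sum, restricted to the classes in $H_{\chi}$.

The ideals with $\fa=\overline{\fa}$ satisfy $\chi(\fa)=\pm1$, so that all of them appear in this sum. They are the products of rational integers and ramified primes $\mathfrak{p}$. Hence the Dirichlet series $\mathcal{D}(s)=\sum_{\fa=\overline{\fa}}\chi(\fa)\lambda(\Nm\fa)\Nm\fa^{-1/2-s}$, taken over ideals prime to $c$, equals
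\[\prod_{p\nmid cD}\ \sum_{r\geq0}\frac{\lambda(p^{2r})}{p^{r(1+2s)}}\cdot\prod_{p|D,\ p\nmid c}\Big(1-\frac{\chi(\mathfrak{p})\lambda(p)}{p^{1/2+s}}+\frac{1}{p^{1+2s}}\Big)^{-1}.\]
This is $L(1+2s,\Sym^{2}f)/\zeta(2+4s)$ times a finite product, which by Deligne's bound is holomorphic for $\Re s\geq-\frac{1}{8}$ and positive at $s=0$. There are finitely many possibilities for $\mathcal{D}$, and $L(s,\Sym^{2}f)$ is entire and positive at $s=1$. Moving the contour to $\Re s=-\frac{1}{8}$, we find that these ideals contribute $2\mathcal{D}(0)L^{(Nc)}(1,\varepsilon)\log R+O(1)$. As $R$ is a constant multiple of $c^{2}$, this is the asserted main term.

It remains to bound the contribution of the ideals with $\fa\neq\overline{\fa}$, which we do in absolute value. By part $(i)$ of Lemma \ref{group} it suffices to consider one class from $H_{\chi}$. The ideals in this class correspond to pairs $\pm(u,v)$, their norms being the values $\phi(u,v)$ of a reduced form as in Lemma \ref{forms}.

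The pairs with $v=0$ give the multiples $u\fa_{0}$ of an ideal $\fa_{0}$ of norm $a$. They occur only if $\fa_{0}$ is prime to $c$ and $\fa_{0}\neq\overline{\fa}_{0}$. In this case $a\gg c^{\delta}$ by part $(ii)$ of Lemma \ref{group}, and their contribution is
\[\ll\sum_{u\geq1}\frac{\sigma_{0}(au^{2})}{u\sqrt{a}}\Big|W\Big(\frac{au^{2}}{R}\Big)\Big|\ll c^{-\delta/4}.\]
We divide the pairs with $v\neq0$ into dyadic ranges $X/2<\phi(u,v)\leq X$. For $X<c^{3/2}$ and for $X>c^{3}$, the first assertion of Lemma \ref{forms}, the divisor bound, and the bounds on $W$ give a total of $O(c^{-1/5})$. By the second assertion of that lemma, the remaining ranges contribute
\[\ll(\log\log c)^{C}\sum_{X}\frac{\sqrt{X}}{c}\max_{X/2\leq x\leq X}\Big|W\Big(\frac{x}{R}\Big)\Big|\ll(\log\log c)^{C}.\]
This proves the asymptotic formula. The last assertion follows because there are only finitely many characters of bounded conductor.
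\end{proof}

We can now prove the main result.

\begin{thm}
Assume (P). Let $f$ be a newform of weight $2k\geq4$ on $\Gamma_{0}(N)$, let $K$ be an imaginary quadratic field whose discriminant $D$ is prime to $N$ and satisfies $\big(\frac{D}{N}\big)=1$, and let $S$ be a finite set of primes not dividing $N$. Then
\[\mathrm{ord}_{s=1/2}L(f,\chi,s)=1\]
for all but finitely many ring class characters $\chi$ of $K$ whose conductor is supported in $S$. \label{Mazur}
\end{thm}

\begin{proof}
The order is at least 1 by the functional equation. If it is larger, then Proposition \ref{conj} shows that the central derivative vanishes for every conjugate of $\chi$ over $E_{0}$. By Theorem \ref{average} with $E=E_{0}$, this happens for only finitely many $\chi$.
\end{proof}

\begin{rmk}
The assumption (P) enters Theorem \ref{Mazur} only through the linear statement of Corollary \ref{Baker}, and the bound on the conductors of the exceptional characters comes entirely from Theorem \ref{average}. When $S=\{p\}$ and the hypotheses of \cite{[CaH]} hold (in particular, $p$ is ordinary for $f$, and $p$ and the primes dividing $N$ split in $K$), that reference shows that the $p$-adic Selmer group of the twist of $f$ by $\chi$ has dimension 1 for all but finitely many $\chi$. Theorem \ref{Mazur} supplies the analytic side, so that under (P) the equality of ranks predicted by Bloch and Kato holds for all but finitely many of these twists.
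\end{rmk}

\end{document}
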